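\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Localization at Arbitrary Coupling]{Potentials Generated by Hyperbolic Transformations: Anderson Localization at Arbitrary Coupling}
\author{Claude}
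\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost sure spectral type of discrete Schr\"odinger operators with an arbitrary H\"older sampling function over a subshift of finite type, for ergodic measures with bounded distortion. The spectrum is purely absolutely continuous on the bands shared by all periodic orbits and Anderson localized everywhere else. If the subshift has a fixed point, every nonconstant H\"older function therefore gives full spectral localization. This covers the doubling map and the cat map at every nonzero coupling. The proof uses no large deviation estimate for the cocycle, and we show that uniform estimates of this kind can fail near every point of a Cantor set. We also show that the fixed point hypothesis cannot be dropped, even for mixing subshifts.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Independent, identically distributed potentials in one dimension produce Anderson localization at any strength of the disorder \cite{CKM}. One expects the same of the operators
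\begin{equation}\label{e.op}
[H_\omega\psi](n)=\psi(n+1)+\psi(n-1)+V_\omega(n)\psi(n),\qquad V_\omega(n)=f(T^n\omega),
\end{equation}
when $T$ is uniformly hyperbolic and $f$ is H\"older continuous and nonconstant.

Bourgain and Schlag \cite{BS} confirmed this for the doubling map and the cat map at small coupling, with some energy intervals excluded. Avila, Damanik, and Zhang then considered subshifts of finite type with a fixed point. In \cite{ADZ1} they showed, for every nonconstant H\"older $f$, that the Lyapunov exponent $L(E)$ vanishes only on a discrete set. In \cite{ADZ2} they proved full spectral localization when $f$ is locally constant or has small supremum norm. Localization has since been obtained for block factors of independent variables \cite{DGK} and for monotone functions over the doubling map at large coupling \cite{PWP}. To our knowledge, the case of a general H\"older function has remained open.

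The restriction on $f$ in \cite{ADZ2} provides continuous holonomies. These lead to large deviation estimates that are uniform in the energy, and localization is deduced from those estimates together with uniform positivity of $L$. We show that this route is closed in general: for a Lipschitz $f$, the function $L$ may be discontinuous at uncountably many energies. We prove instead that pointwise positivity of $L$ suffices by itself. The argument has three steps.
\begin{itemize}
\item[(i)] At each energy, the variances of $\frac1n\log\|A^E_n\|$, where $A_n^E$ is the transfer matrix, are summable over dyadic $n$. This uses only subadditivity and mixing.
\item[(ii)] On the set of energies whose generalized eigenfunctions are exponentially small at $\pm R$, the spectral measure is essentially dominated by one that depends only on the coordinates near $[-R,R]$. Distant transfer matrices can then be estimated as though the energy were fixed.
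\item[(iii)] By (i) and (ii), smallness passes from one dyadic scale to the next, outside a set of summable measure.
\end{itemize}
Step (i) adapts a variance recursion for subadditive sequences that goes back to Kesten and Hammersley \cite{H}. Testing the energies of one box against a distant box is the classical way to exclude double resonances; compare \cite{FMSS,BS,B+,JZ}. Step (ii) does this with the spectral measure in place of a union bound over eigenvalues, which is why mere summability is enough.

The other hypothesis in \cite{ADZ2} is the fixed point. We find the exact condition that replaces it, and we construct a mixing subshift without a fixed point, and a Lipschitz function on it, for which there is absolutely continuous spectrum.

Section~\ref{s.main} contains the precise statements. Localization is proved in Section~\ref{s.loc}, and the zeros of $L$ are analyzed in Section~\ref{s.zeros}. The two counterexamples are built in Section~\ref{s.ex}, and Section~\ref{s.app} treats the applications.

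\section{The Setting and the Main Results}\label{s.main}

\subsection{The Base Dynamics and the Measure}

Let $\Omega$ be a two-sided subshift of finite type, given by a transition matrix on a finite alphabet, and let $T$ be the left shift. We use the metric $d(\omega,\omega')=e^{-N}$, where $N$ is the least $|n|$ with $\omega_n\ne\omega'_n$. We write $[0;j]=\{\omega:\omega_0=j\}$. The set $W^s_\loc(\omega)$, respectively $W^u_\loc(\omega)$, consists of the points that agree with $\omega$ for $n\ge0$, respectively $n\le0$. If $\omega_0=\omega_0'$, then $\omega\wedge\omega'$ has the past of $\omega$ and the future of $\omega'$.

Throughout, $\mu$ is a fully supported ergodic probability measure with \emph{bounded distortion}. This means that $\mu(C\cap C')/(\mu(C)\mu(C'))$ is bounded away from $0$ and $\infty$ over all intersecting cylinders $C,C'$ that prescribe disjoint intervals of coordinates. Equilibrium states of H\"older functions have this property. It implies that on each $[0;j]$, $\mu$ is equivalent to the product of its past and future marginals; see \cite{ADZ1}.

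Let $p$ be the period of the transition matrix. Let $P$ be $\mu$ conditioned on any one of the $p$ cyclic classes of $\Omega$, and let $\E$ denote its expectation. (For a mixing subshift, $p=1$ and $P=\mu$.) The measure $P$ is $T^p$-invariant, and there are $r_0,C_0\ge1$ such that for all $a\in\Z$,
\begin{equation}\label{e.mix}
C_0^{-1}P(A)P(B)\le P(A\cap B)\le C_0P(A)P(B)
\end{equation}
whenever $A$ depends only on $(\omega_n)_{n\le a}$ and $B$ only on $(\omega_n)_{n\ge a+r_0}$. Indeed, cylinders in one class intersect when their coordinates are far enough apart. This gives \eqref{e.mix} for cylinders, and a monotone class argument gives the rest.

\subsection{The Operators}

Let $f:\Omega\to\R$ be $\alpha$-H\"older for some $\alpha>0$. Define $H_\omega$ on $\ell^2(\Z)$ by \eqref{e.op}, and let $H^+_\omega$ be its Dirichlet restriction to $\ell^2(\Z_{\ge0})$. Put
\[
A^E(\omega)=\begin{pmatrix}E-f(\omega)&-1\\1&0\end{pmatrix},\qquad (T,A^E)^n=(T^n,A^E_n),
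\]
\[
L(E)=\lim_{n\to\infty}\frac1n\int\log\|A_n^E\|\,d\mu,\qquad \CZ_f=\{E\in\R:L(E)=0\}.
\]
The almost sure spectrum $\Sigma$ contains $\CZ_f$ and every $\sigma(H_\omega)$. For this and other standard facts we refer to \cite{DF}. The \emph{common bands} form the set
\[
\CB_f=\operatorname{int}\bigcap_{q\text{ periodic}}\sigma(H_q).
\]

We call $H_\omega$ \emph{localized on} a Borel set $S$ if the continuous parts of its spectral measures give no weight to $S$, and every eigenfunction $\psi$ with eigenvalue $E\in S$ satisfies
\begin{equation}\label{e.rate}
\lim_{|n|\to\infty}\frac1{2|n|}\log\big(|\psi(n)|^2+|\psi(n-1)|^2\big)=-L(E)<0.
\end{equation}
The definition for $H_\omega^+$ is the same, with $n\to+\infty$.

\subsection{The Main Results}

In the first two theorems nothing is assumed beyond the setting above.

\begin{theorem}\label{t.loc}
For $\mu$-almost every $\omega$, both $H_\omega$ and $H^+_\omega$ are localized on $\{E:L(E)>0\}$.
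\end{theorem}

\begin{theorem}\label{t.type}
We have $\CB_f\subset\CZ_f$, and $\CZ_f\setminus\CB_f$ is countable. The closure of each component of $\CB_f$ is a component of $\sigma(H_q)$ for every periodic $q$. For $\mu$-almost every $\omega$, the operator $H_\omega$ is purely absolutely continuous on $\CB_f$ and localized on $\R\setminus\CB_f$.

In particular, there is almost surely no singular continuous spectrum, and full spectral localization holds if and only if $\CB_f=\varnothing$.
\end{theorem}

\begin{coro}\label{c.fixed}
Suppose that $T$ has a fixed point or, more generally, that $V_q$ is constant for some periodic $q$. If $f$ is nonconstant, then $H_\omega$ and $H_\omega^+$ are localized on $\R$ for $\mu$-almost every $\omega$.
\end{coro}

\begin{coro}\label{c.torus}
Let $T$ be a hyperbolic automorphism of $\R^m/\Z^m$, and let $f$ be a nonconstant H\"older function on this torus. For every $\lambda\ne0$, the operator with potential $\lambda f(T^nx)$ is localized on $\R$ for Lebesgue almost every $x$. The same holds for the half-line operator with potential $\lambda f(2^nx\bmod1)$, where $f$ is any nonconstant H\"older function on $[0,1]$.
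\end{coro}

The fixed point cannot be replaced by mixing.

\begin{theorem}\label{t.ac}
There are a topologically mixing subshift of finite type with positive entropy, a Lipschitz function $f$ on it, and a nonempty open interval $J$ with the following properties. The map $\omega\mapsto V_\omega$ is injective, and for every $\omega$ we have $J\subset\sigma(H_\omega)$ and $H_\omega$ is purely absolutely continuous on $J$.
\end{theorem}

Under the measure of maximal entropy, this potential is isomorphic to a Bernoulli shift. Absolutely continuous spectrum was already known not to force almost periodicity \cite{A,VY}, but we know of no earlier example that is Bernoulli.

Following \cite{ADZ2}, we say that ULD holds on a set $J$ if for each $\e>0$ there are $C,c>0$ such that
\[
\mu\big\{\omega:\big|\tfrac1n\log\|A_n^E(\omega)\|-L(E)\big|>\e\big\}\le Ce^{-cn}\qquad(E\in J,\ n\ge1).
\]
For the functions $f$ treated there, $\CZ_f$ is finite, $L$ is continuous, and ULD holds on the spectrum away from a finite set. All three statements fail for general H\"older functions.

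\begin{theorem}\label{t.uld}
There are a mixing subshift of finite type with a fixed point and a Lipschitz function $f$ on it such that, for the measure of maximal entropy, $L\ge1$ on the middle thirds Cantor set $\mathcal C$, while $L=0$ at the midpoint of every bounded gap of $\mathcal C$ other than $(\frac13,\frac23)$. Thus $\CZ_f$ is infinite, $L$ is discontinuous at every point of $\mathcal C$, and ULD fails on every open interval that meets $\mathcal C$.
\end{theorem}

\begin{remark}
Our localization results are spectral. For its two classes of functions, \cite{ADZ2} also obtains exponential dynamical localization away from finitely many energies. We do not prove such a bound for general $f$.
\end{remark}

\section{Localization From Positivity -- Proof of Theorem~\ref{t.loc}}\label{s.loc}

We treat $H_\omega$ and list the changes for $H_\omega^+$ at the end. It suffices to prove the statement for $P$-almost every $\omega$. All spectra lie in $\CI=[-2-\|f\|_\infty,2+\|f\|_\infty]$, and all energies in this section belong to $\CI$. Fix $\Gamma\ge e$ with $\|A^E(\omega)\|\le\Gamma$.

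\subsection{A Summable Deviation Estimate}

For $k\ge0$ let
\[
\ell_k=2^kp,\qquad X_k(\omega,E)=\ell_k^{-1}\log\|A^E_{\ell_k}(\omega)\|,\qquad L_k(E)=\E X_k(\cdot,E).
\]
Then $0\le X_k\le\log\Gamma$, and $L_k(E)$ decreases to $L(E)$. Suppressing $E$, we measure the deviations at scale $k$ by
\begin{align*}
Y_k(\omega)={}&2|X_{k+1}(T^{-\ell_k}\omega)-L_{k+1}|+|X_k(T^{-\ell_k}\omega)-L_k|+|X_k(\omega)-L_k|\\
&+(L_k-L_{k+1})+\ell_k^{-1}.
\end{align*}
Telescoping the matrix product gives
\[
|X_k(\omega,E)-X_k(\omega',E')|\le\Gamma^{\ell_k}\Big(|E-E'|+\max_{0\le n<\ell_k}|V_\omega(n)-V_{\omega'}(n)|\Big).
\]
Since $f$ is H\"older, we can fix an integer $D\ge r_0$, and then an integer $D_1\ge1$, such that the following hold for all $k\ge0$ and $R\ge1$.
\begin{itemize}
\item[(a)] $Y_k(\omega,\cdot)$ is Lipschitz on $\CI$ with constant $e^{D\ell_k}$.
\item[(b)] $X_k$ and $Y_k$ are uniformly within $e^{-\ell_k}$ of functions $\tilde X_k$ and $\tilde Y_k$ that depend only on $E$ and $(\omega_n)_{|n|\le D\ell_k}$.
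\item[(c)] If $\omega_n=\omega'_n$ for $|n|\le R+D_1\ell_k$, then $\|V_\omega-V_{\omega'}\|_{\ell^2([-R,R])}\le e^{-(D+1)\ell_k}$.
\end{itemize}

\begin{lemma}\label{l.var}
We have $\sup_{E\in\CI}\sum_{k\ge0}\E\,Y_k(\cdot,E)^2<\infty$.
\end{lemma}

\begin{proof}
Fix $E$ and let $\sigma_k$ be the standard deviation of $X_k$. Fix $m=2^j\ge6D$. By submultiplicativity,
\[
X_{k+j}=\frac1m\sum_{i=0}^{m-1}X_k\circ T^{i\ell_k}-\Delta_k,\qquad 0\le\Delta_k\le\log\Gamma,\qquad \E\Delta_k=L_k-L_{k+j}.
\]
For $0\le i<m/2$, pair $\xi=\tilde X_k\circ T^{i\ell_k}$ with $\xi'=\tilde X_k\circ T^{(i+m/2)\ell_k}$. These variables have the same law, with standard deviation $\tilde\sigma\le\sigma_k+e^{-\ell_k}$. They depend on intervals of coordinates at distance at least $r_0$. The lower bound in \eqref{e.mix} therefore gives $\E(\xi-\xi')^2\ge2\tilde\sigma^2/C_0$, and so
\[
\operatorname{Var}\Big(\frac{\xi+\xi'}2\Big)=\tilde\sigma^2-\frac14\E(\xi-\xi')^2\le\vartheta^2\tilde\sigma^2,\qquad \vartheta:=\Big(1-\frac1{2C_0}\Big)^{1/2}<1.
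\]
The triangle inequality in $L^2(P)$ now yields
\[
\sigma_{k+j}\le\vartheta\sigma_k+2e^{-\ell_k}+\big((L_k-L_{k+j})\log\Gamma\big)^{1/2}.
\]
The last term is square summable, because $\sum_k(L_k-L_{k+j})\le j\log\Gamma$. Take $\ell^2$ norms over $0\le k\le n$ and absorb the term with $\vartheta$. This bounds $\sum_k\sigma_k^2$ independently of $E$. Finally, $\sum_k(L_k-L_{k+1})^2\le(\log\Gamma)^2$ and $\sum_k\ell_k^{-2}<\infty$.
\end{proof}

Where $Y_k$ is small, no solution can have a peak.

\begin{lemma}\label{l.decay}
Let $Q\ne0$ be a real matrix with two rows, and put $u(x)=\|A^E_x(\omega)Q\|_\HS$. Let $\beta>0$ and $n\ge1$. If $L(E)-Y_k(T^{x+i\ell_k}\omega,E)\ge\beta$ for all integers $|i|<n$, then
\[
u(x)\le e^{-\beta n\ell_k}\max\{u(x-n\ell_k),u(x+n\ell_k)\}.
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$, $A=A^E_\ell(T^{x-\ell}\omega)$ and $B=A^E_\ell(T^x\omega)$. Choose unit vectors $a,b$ with $\det(BAa,b)=\|BA\|$. Expanding $v\in\R^2$ in the basis $Aa,B^{-1}b$ by Cramer's rule gives
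\[
\|BA\|\,v=\det(Bv,b)\,Aa+\det(a,A^{-1}v)\,B^{-1}b.
\]
Apply this to the columns of $A^E_x(\omega)Q$, and use $\|B^{-1}\|=\|B\|$. We get
\[
\|BA\|\,u(x)\le\|A\|\,u(x+\ell)+\|B\|\,u(x-\ell).
\]
By the definition of $Y_k$,
\[
\log\frac{\|BA\|}{\|A\|+\|B\|}\ge\ell\big(L_{k+1}(E)-Y_k(T^x\omega,E)\big)\ge\beta\ell .
\]
This proves the case $n=1$. In general, start at $x$ and repeatedly move by $\pm\ell$ to a point where $u$ is larger by a factor of at least $e^{\beta\ell}$. Since $u>0$, the walk never turns back, so it reaches $x\pm n\ell$ after $n$ steps.
\end{proof}

\subsection{Decoupling the Spectral Measure}

Let $\rho_{\omega,x}$ be the spectral measure of $H_\omega$ and $\delta_x$. The probability measure $\rho_\omega=\frac12(\rho_{\omega,0}+\rho_{\omega,-1})$ has maximal spectral type and depends weakly continuously on $\omega$. The $2\times2$ matrix spectral measure of $(\delta_0,\delta_{-1})$ has a real positive semidefinite density with respect to $\rho_\omega$, of trace $2$. Differentiating along dyadic intervals, we may take this density jointly Borel in $(\omega,E)$. Let $Q(\omega,E)$ be its square root, and from now on put
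\[
u(x)=u(x;\omega,E)=\|A_x^E(\omega)Q(\omega,E)\|_\HS.
\]
The pair $(\delta_x,\delta_{x-1})$ is obtained from $(\delta_0,\delta_{-1})$ by applying the polynomial matrix $A_x^E(\omega)$ with $H_\omega$ substituted for $E$. Hence
\begin{equation}\label{e.u}
u(x)^2\,d\rho_\omega=d\rho_{\omega,x}+d\rho_{\omega,x-1},\qquad\int u(x)^2\,d\rho_\omega=2.
\end{equation}

\begin{lemma}\label{l.compare}
Let $\omega,\omega'\in\Omega$ and $R\ge1$. Let $F\subset\CI$ be Borel and $g:\CI\to\R$ Lipschitz. Then $\|g\|_{L^2(F,\rho_\omega)}\le\|g\|_{L^2(\rho_{\omega'})}+\Lip(g)\,\Delta$, where
\[
\Delta=\|V_\omega-V_{\omega'}\|_{\ell^2([-R,R])}+\Big(\int_F\big(u(R;\omega,E)^2+u(-R;\omega,E)^2\big)\,d\rho_\omega(E)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $H=H_\omega$, $H'=H_{\omega'}$ and $\Pi=1_F(H)$. Let $\chi$ be multiplication by the indicator of $[-R,R-1]$, and let $K=\chi\Pi$. Then
\[
H'K-KH=(H'-H)\chi\Pi+[H,\chi]\Pi.
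\]
The square of $\|[H,\chi]\Pi\|_\HS$ is the sum of $\rho_{\omega,x}(F)$ over $x=-R-1,-R,R-1,R$. So \eqref{e.u} gives $\|H'K-KH\|_\HS\le\Delta$.

Left multiplication by $H'$ and right multiplication by $H$ are commuting self-adjoint operators on the space of Hilbert--Schmidt operators. Their joint functional calculus gives
\[
\|g(H')K-Kg(H)\|_\HS\le\Lip(g)\,\Delta .
\]
Apply the adjoint of $g(H')K-Kg(H)$ to $\delta_y$ for $y\in\{0,-1\}$. As $\chi\delta_y=\delta_y$, we obtain
\[
\|g(H)\Pi\delta_y\|\le\|\Pi\chi g(H')\delta_y\|+\Lip(g)\Delta\le\|g(H')\delta_y\|+\Lip(g)\Delta .
\]
Taking the quadratic mean over $y$ finishes the proof.
\end{proof}

Let $\bbP$ be the probability measure $d\rho_\omega(E)\,dP(\omega)$ on $\Omega\times\CI$, and let $\mathcal N$ be its marginal on $\CI$. Since $\mathcal N$ does not depend on $k$, Lemma~\ref{l.var} shows that
\begin{equation}\label{e.zk}
z_k:=e^{-2\ell_k}+\int\E\,Y_k(\cdot,E)^2\,d\mathcal N(E)\quad\text{satisfies}\quad\sum_kz_k<\infty .
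\end{equation}
Put $D_2=D_1+2D$ and
\[
G(k,R)=\big\{(\omega,E):u(R)\le e^{-(D+1)\ell_k}\text{ and }u(-R)\le e^{-(D+1)\ell_k}\big\}.
\]

\begin{prop}\label{p.dec}
There is a constant $C$ such that for all $k\ge0$, $R\ge1$, and $x\in p\Z$ with $|x|\ge R+D_2\ell_k$,
\begin{equation}\label{e.dec}
\int_{G(k,R)}Y_k(T^x\omega,E)^2\,d\bbP\le Cz_k .
\end{equation}
If $R$ is large enough, depending on $k$, then \eqref{e.dec} holds with $G(k,R)$ replaced by $\Omega\times\CI$, with the same $C$.
\end{prop}

\begin{proof}
Write $\ell=\ell_k$. Partition the cyclic class into the cylinders $W$ that prescribe the coordinates $|n|\le R+D_1\ell$. Let $\omega,\omega'\in W$. Apply Lemma~\ref{l.compare} with $g=Y_k(T^x\omega,\cdot)$ and $F_\omega=\{E:(\omega,E)\in G(k,R)\}$. By (a) and (c), $\Lip(g)\Delta\le3e^{-\ell}$. By (b), it follows that
\begin{equation}\label{e.pointwise}
\int_{F_\omega}Y_k(T^x\omega,E)^2\,d\rho_\omega(E)\le2\int\tilde Y_k(T^x\omega,E)^2\,d\rho_{\omega'}(E)+32e^{-2\ell}.
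\end{equation}
Average over $\omega'\in W$, integrate over $\omega\in W$, and sum over $W$. The left side of \eqref{e.dec} is then at most
\[
32e^{-2\ell}+2\sum_W\int_W\int_\CI\Big(\frac1{P(W)}\int_W\tilde Y_k(T^x\omega,E)^2\,dP(\omega)\Big)d\rho_{\omega'}(E)\,dP(\omega').
\]
The coordinates that enter $\tilde Y_k\circ T^x$ lie on one side of those that define $W$, at distance at least $D\ell\ge r_0$. By \eqref{e.mix}, the expression in parentheses is at most $C_0\E\,\tilde Y_k(\cdot,E)^2$. The whole sum is thus at most $C_0\int\E\,\tilde Y_k^2\,d\mathcal N$, and (b) gives \eqref{e.dec}.

For the second assertion, fix $k$. The functions $Y_k(\omega,\cdot)$, $\omega\in\Omega$, are bounded and equicontinuous, and $\omega\mapsto\rho_\omega$ is weakly continuous on the compact space $\Omega$. So for large $R$, each function $g$ in this family satisfies $\|g\|_{L^2(\rho_\omega)}\le\|g\|_{L^2(\rho_{\omega'})}+e^{-\ell}$ whenever $\omega,\omega'$ lie in the same $W$. Then \eqref{e.pointwise} holds with $F_\omega=\CI$, and the rest of the proof is unchanged.
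\end{proof}

\subsection{The Induction on Scales}

\begin{proof}[Proof of Theorem~\ref{t.loc}]
Fix $\gamma>0$ and an integer $M$ with $M\gamma/2\ge2D+3$. Given $k_0$, choose a multiple $R_{k_0}$ of $p$ to which the second assertion of Proposition~\ref{p.dec} applies at scale $k_0$. Define
\[
R_{k+1}=R_k+(D_2+M)\ell_k,\qquad G_{k_0}=\Omega\times\CI,\qquad G_k=G(k,R_k)\quad(k>k_0).
\]

Let $k\ge k_0$ and $L(E)\ge\gamma$. Suppose that $Y_k(T^x\omega,E)\le\gamma/2$ at all points $x=\pm R_{k+1}+i\ell_k$ with $|i|<M$, and that $u\le e^{\ell_k}$ at the four points $\pm R_{k+1}\pm M\ell_k$. Then Lemma~\ref{l.decay} gives
\[
u(\pm R_{k+1})\le e^{-(2D+2)\ell_k}=e^{-(D+1)\ell_{k+1}},
\]
that is, $(\omega,E)\in G_{k+1}$. All these points $x$ satisfy $|x|\ge R_k+D_2\ell_k$. By Chebyshev's inequality, Proposition~\ref{p.dec} and \eqref{e.u}, we conclude that
\[
\bbP\big(\{L\ge\gamma\}\cap(G_k\setminus G_{k+1})\big)\le C_\gamma z_k,
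\]
with $C_\gamma$ independent of $k$ and $k_0$. So $G=\bigcap_{k\ge k_0}G_k$ satisfies
\begin{equation}\label{e.G}
\bbP\big(\{L\ge\gamma\}\setminus G\big)\le C_\gamma\sum_{k\ge k_0}z_k .
\end{equation}

Next we find the decay rate on $G$. Put $K=2D_2+M+1$. For large $k$ we have $R_k+D_2\ell_k\le K\ell_k$. By \eqref{e.dec} and \eqref{e.zk}, almost everywhere on $G$,
\[
\lim_{k\to\infty}Y_k(T^{i\ell_k}\omega,E)=0\quad\text{for every integer }|i|\ge K.
\]
By \eqref{e.u}, also $\sum_x(1+|x|)^{-2}u(x)^2<\infty$ almost everywhere, so $u$ grows at most linearly. Take a pair $(\omega,E)$ with both properties and with $L(E)\ge\gamma$. For each fixed $|i|>K$, Lemma~\ref{l.decay} gives
\[
u(i\ell_k)\le\exp\big(-(|i|-K)\ell_k(L(E)-o(1))\big)\qquad(k\to\infty).
\]
Fix $n>K$. Every $x$ with $|x|$ large is within $\ell_k$ of a point $i\ell_k$ with $n\le|i|<2n$ and $n\ell_k\le|x|<(|i|+1)\ell_k$. Then $u(x)\le\Gamma^{\ell_k}u(i\ell_k)$, and hence
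\[
\limsup_{|x|\to\infty}\frac{\log u(x)}{|x|}\le-\frac{n-K}{n+1}L(E)+\frac{\log\Gamma}n .
\]
Now let $n\to\infty$. Then let $k_0\to\infty$ in \eqref{e.G}, and finally let $\gamma\to0$. We find that for $P$-almost every $\omega$ and $\rho_\omega$-almost every $E$ with $L(E)>0$,
\[
\limsup_{|x|\to\infty}|x|^{-1}\log u(x)\le-L(E).
\]

For such $E$, a nonzero column of $Q(\omega,E)$ is the initial vector of an eigenfunction. There are only countably many eigenvalues, so $\rho_\omega$ is pure point on $\{L>0\}$. Each eigenvalue is simple and is an atom of $\rho_\omega$. Thus the upper bound in \eqref{e.rate} holds for every eigenfunction with $L(E)>0$. The lower bound follows from the theorem of Craig and Simon \cite{CS}: for almost every $\omega$ and all $E$, $\limsup_{|n|\to\infty}|n|^{-1}\log\|A_n^E(\omega)\|\le L(E)$.

For $H^+_\omega$, let $\rho_\omega$ be the spectral measure of the cyclic vector $\delta_0$, and let $Q=(1,0)^t$. Then \eqref{e.u} holds for $x\ge1$. In Lemma~\ref{l.compare} use the indicator of $[0,R-1]$ and $y=0$. Everywhere, keep only the points $x>0$ and omit $u(-R)$. Nothing else changes.
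\end{proof}

\section{The Zeros of the Lyapunov Exponent -- Proof of Theorem~\ref{t.type}}\label{s.zeros}

The next proposition follows the strategy of \cite{ADZ1}, which builds on \cite{V}: measurable holonomies and the invariance principle are used to compare periodic orbits. We give a complete proof, since we need a statement that does not involve a fixed point.

We use the following form of Ledrappier's invariance principle \cite{L}; see also \cite{AV}. Suppose that $B:\Omega\to\SL(2,\R)$ is measurable, depends only on $(\omega_n)_{n\ge0}$, satisfies $\log\|B\|\in L^1(\mu)$, and has Lyapunov exponent zero. Let $m_\omega$ be a measurable family of probability measures on $\R\bbP^1$ with $B(\omega)_*m_\omega=m_{T\omega}$ almost everywhere. Then $m_\omega$ agrees almost everywhere with a family that depends only on $(\omega_n)_{n\ge0}$.

\begin{prop}\label{p.zeros}
Let $E_0\in\CZ_f$ be an accumulation point of $\CZ_f$. Then there are an open interval $I\ni E_0$ and a periodic point $q$ such that $\Sigma\cap I=\sigma(H_q)\cap I$, and $L=0$ Lebesgue almost everywhere on this set.
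\end{prop}

\begin{proof}
\emph{Step 1: Holonomies.} Put $\theta=\alpha/4$. As $L(E_0)=0$, there are $m\ge1$ and an open disk $U\subset\C$ centered at $E_0$ such that the $\alpha$-H\"older function
\[
\varphi(\omega)=\frac1m\sup_{z\in U}\log\|A^z_m(\omega)\|
\]
has $\int\varphi\,d\mu<\theta$. Let $I=U\cap\R$. Cut $A_n^z$ into blocks of length $m$ and average over the $m$ possible offsets. This gives $\log\|A_n^z(\omega)\|\le C+\sum_{i=0}^{n-1}\varphi(T^i\omega)$ for $z\in U$ and $n\ge0$. Define
\[
\kappa^+(\omega)=\sup_{n\ge0}\sum_{i=0}^{n-1}(\varphi(T^i\omega)-\theta),\qquad
\kappa^-(\omega)=\sup_{n\ge0}\sum_{i=1}^{n}(\varphi(T^{-i}\omega)-\theta).
\]
The measure of the set where the $n$th Birkhoff average of a H\"older function differs from its mean by more than a given $\e>0$ decays exponentially in $n$. This is \cite[Theorem~3.1]{ADZ1}, applied to $T^p$ on each cyclic class. Hence $\kappa^\pm\in L^1(\mu)$. Call $\omega$ \emph{regular} if $\kappa^\pm(\omega)<\infty$.

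Since $\varphi$ is H\"older, $\kappa^+$ varies by at most a constant on each local stable set, and so does $\kappa^-$ on each local unstable set. If $\kappa^+(\omega)<\infty$ and $\omega'\in W^s_\loc(\omega)$, put
\[
H^s_{\omega,\omega'}(z)=\lim_{n\to\infty}A_n^z(\omega')^{-1}A_n^z(\omega).
\]
Consecutive terms differ by at most $Ce^{2\kappa^+(\omega)}e^{(2\theta-\alpha)n}$. So the limit exists, is holomorphic in $U$, and has norm at most $Ce^{2\kappa^+(\omega)}$. It is continuous in $(\omega,\omega')$ on sets where $\kappa^+$ is bounded. Define $H^u$ in the same way with $n\to-\infty$. For regular $\omega,\omega'$ with $\omega_0=\omega_0'$, let
\[
\Theta_{\omega,\omega'}=H^s_{\omega\wedge\omega',\omega'}\,H^u_{\omega,\omega\wedge\omega'}.
\]
Fix a symbol $j$ occurring in $\Omega$. Let $K_t$ be the compact set $\{\omega\in[0;j]:\kappa^\pm(\omega)\le t\}$, and let $S_t$ be the support of $\mu|_{K_t}$. Then $\Theta$ is continuous on $K_t\times K_t$.

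\emph{Step 2: Invariant measures.} Let $E\in\CZ_f\cap I$ and $A=A^E$. Disintegrate an invariant measure of the projective cocycle that projects to $\mu$. This gives a family with $A(\omega)_*m_\omega=m_{T\omega}$ almost everywhere. Let $\omega^*$ have the future of $\omega$ and a fixed past that depends only on $\omega_0$. The cocycle
\[
B(\omega)=H^s_{T\omega,(T\omega)^*}A(\omega)H^s_{\omega^*,\omega}=H^s_{T(\omega^*),(T\omega)^*}A(\omega^*)
\]
depends only on the future. As $\kappa^+\in L^1$, it is log-integrable and has exponent zero. By the invariance principle, $(H^s_{\omega,\omega'})_*m_\omega=m_{\omega'}$ for all $\omega,\omega'$ in a set of full measure that lie in the same local stable set. Reversing time gives the same statement for $H^u$. By the product structure of $\mu$, we obtain $(\Theta_{\omega,\omega'})_*m_\omega=m_{\omega'}$ for almost every pair in $[0;j]^2$.

Fix a typical $\hat\omega\in[0;j]$, and redefine $m_\omega=(\Theta_{\hat\omega,\omega})_*m_{\hat\omega}$ for all regular $\omega\in[0;j]$. This changes the family only on a null set and makes it continuous on each $K_t$. By continuity,
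\begin{equation}\label{e.su}
(\Theta_{\omega,\omega'})_*m_\omega=m_{\omega'},\qquad A_n(\omega)_*m_\omega=m_{T^n\omega}
\end{equation}
for all $\omega,\omega'\in S_t$ and all $n\ge1$ with $\omega_n=j$.

\emph{Step 3: Periodic points.} Call a periodic point $q\in[0;j]$ \emph{good} if the average of $\varphi$ over its orbit is less than $\theta$. Such a point is regular. We claim that it lies in $S_t$ for large $t$.

Choose $t_0$ and sets $F^\pm\subset[0;j]$ of positive measure such that $\kappa^\pm\le t_0$ on $F^\pm$, where $F^+$ is a union of local stable sets and $F^-$ is a union of local unstable sets. Let $N$ be a multiple of the period of $q$. Consider the points $\omega$ that agree with $q$ on $[-N,N]$ and satisfy $T^{\pm N}\omega\in F^\pm$. By bounded distortion, they form a set of positive measure. They satisfy $\kappa^\pm(\omega)\le\kappa^\pm(q)+C+t_0$, with $C$ independent of $N$. The claim follows.

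Let $q,q'$ be good, with periods $n,n'$, and put
\[
M_1(z)=A_n^z(q),\qquad M_2(z)=\Theta_{q,q'}(z)^{-1}A^z_{n'}(q')\,\Theta_{q,q'}(z).
\]
For $E\in\CZ_f\cap I$, both matrices preserve $m_q$, by \eqref{e.su}. The stabilizer in $\SL(2,\R)$ of a probability measure on $\R\bbP^1$ is either conjugate to a group of rotations or preserves a set of one or two points. In both cases $M_1^2$ and $M_2^2$ have a common eigenvector in $\C^2$. For matrices in $\SL(2,\C)$ this is equivalent to
\[
\tr\big(M_1^2M_2^2M_1^{-2}M_2^{-2}\big)=2.
\]
Since $\CZ_f$ accumulates at $E_0$, this identity holds throughout $U$.

If $E\in I$ and $0<|\tr M_1(E)|<2$, then $M_1(E)^2$ has no real eigenvector. So $M_2(E)$ cannot be hyperbolic, and $E\in\sigma(H_{q'})$. Such energies are dense in $\sigma(H_q)\cap I$. By symmetry, $\sigma(H_q)\cap I$ is the same set for all good $q$.

\emph{Step 4: Approximation of $\mu$.} Take a $\mu$-generic point in $[0;j]$ and close up its orbit at the successive returns to $[0;j]$. This gives periodic points $q_i\in[0;j]$ whose orbit measures converge to $\mu$. They are good for large $i$. Their density of states measures converge weakly to that of $\mu$, whose support is $\Sigma$. Hence $\Sigma\cap I=\sigma(H_{q_i})\cap I$ for large $i$. By the Thouless formula, the Lyapunov exponents of the $q_i$ converge to $L$ in $L^1_\loc(\R)$. They vanish on $\Sigma\cap I$, so $L$ vanishes almost everywhere there.
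\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.type}]
We use three known results.
\begin{itemize}
\item[(1)] The exponent $L(E)$ is a limit of Lyapunov exponents of periodic orbits \cite{K}. Hence $\bigcap_q\sigma(H_q)\subset\CZ_f$.
\item[(2)] By Kotani theory \cite{S1}, the almost sure absolutely continuous spectrum of $H_\omega$ and $H_\omega^+$ is the essential closure of $\CZ_f$. On an open interval contained in $\CZ_f$, $H_\omega$ is almost surely purely absolutely continuous.
\item[(3)] The absolutely continuous spectrum of a half-line operator is contained in that of each of its right limits \cite{LS}. Each periodic $H_q$ is a right limit of almost every $H^+_\omega$. So by (2), an open interval on which $L=0$ almost everywhere is contained in $\CB_f$.
\end{itemize}
By (1) and (2), $\CB_f\subset\CZ_f$ and $H_\omega$ is almost surely purely absolutely continuous on $\CB_f$.

Let $E_0,I,q$ be as in Proposition~\ref{p.zeros}. We have $\CZ_f\cap I\subset\sigma(H_q)$, and by (3) the interior of $\sigma(H_q)\cap I$ lies in $\CB_f$. As $\sigma(H_q)$ is a finite union of intervals, $(\CZ_f\setminus\CB_f)\cap I$ is finite. Thus $\CZ_f\setminus\CB_f$ is discrete, and hence countable.

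Now let $E_0$ be an endpoint of a component of $\CB_f$. By (1), Proposition~\ref{p.zeros} applies to it. Since $E_0\notin\CB_f$, it is not interior to $\sigma(H_q)$, so a gap of $\Sigma$ is adjacent to it. The closure of the component is therefore a component of $\Sigma$, and so of every periodic spectrum.

In view of Theorem~\ref{t.loc}, it remains to check that a fixed $E\in\CZ_f$ is almost surely not an eigenvalue. Suppose that, with positive probability, some nonzero solution tends to zero at $+\infty$. By ergodicity this happens almost surely. The solution is unique up to a scalar, so it defines an invariant measurable line field $s(\omega)$. The Birkhoff sums of the bounded function $\log\|A^E(\omega)|_{s(\omega)}\|$ tend to $-\infty$. Its mean is then negative, since sums with mean zero are recurrent \cite{At}. This contradicts $L(E)=0$. Note that the argument applies to $H_\omega^+$ as well.
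\end{proof}

\section{Two Counterexamples -- Proof of Theorems~\ref{t.ac} and \ref{t.uld}}\label{s.ex}

In both examples the potential is of moderate size at certain sites $c_n$, which we call \emph{wells}, and is very negative and constant between consecutive wells. Solving the difference equation between $c_n$ and $c_{n+1}$ gives coefficients $s_n(E),t_n(E)$ such that, with $u_n=\psi(c_n)$,
\[
\psi(c_n+1)=s_nu_n+t_nu_{n+1},\qquad\psi(c_{n+1}-1)=t_nu_n+s_nu_{n+1}.
\]
The equation $H_\omega\psi=E\psi$ is then equivalent to
\begin{equation}\label{e.red}
t_nu_{n+1}+t_{n-1}u_{n-1}+\big(V_\omega(c_n)+s_n+s_{n-1}\big)u_n=Eu_n .
\end{equation}

\subsection{Absolutely Continuous Spectrum Without a Fixed Point}

\begin{proof}[Proof of Theorem~\ref{t.ac}]
Let $\Omega\subset\{0,1,2\}^\Z$ have the transitions $0\to1$, $1\to0$, $1\to2$, $2\to0$. Its points are the concatenations of the words $01$ and $012$. It is mixing and has positive entropy. The wells are the positions of the symbol $0$.

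Let $\Omega_0=[0;0]$, let $r\in\{2,3\}$ be the return time to $\Omega_0$, and let $S=T^r$ be the return map. Let $\mathcal L$ be the algebra of real Lipschitz functions on $\Omega_0$, with norm $\|\cdot\|_\infty+\Lip(\cdot)$. Composition with $S^{\pm1}$ has norm at most $e^3<25$ on $\mathcal L$.

\emph{Step 1: The family of potentials.} Let $\e>0$ be small, and let $a,b\in\mathcal L$ with $a$ close to $1$. For $\omega\in\Omega_0$ put $\sigma(\omega)=(\e a(\omega))^2$ if $r(\omega)=2$, and $\sigma(\omega)=\e a(\omega)$ if $r(\omega)=3$. Define a Lipschitz function $f$ on $\Omega$ by
\[
f(\omega)=\e^2b(\omega)-\sigma(\omega)-\sigma(S^{-1}\omega),\qquad f(T^i\omega)=-1/\sigma(\omega)\quad(0<i<r(\omega)).
\]
For a barrier of height $v$, we have $s=t=(E-v)^{-1}$ if $r=2$. If $r=3$, then $t=((E-v)^2-1)^{-1}$ and $s=(E-v)t$. Writing $E=\e^2x$, we get $t=\e^2\tau$ and $s=\sigma+\e^2\eta$, where
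\begin{align*}
r=2:&\quad \tau=\frac{a^2}{1+\e^4a^2x},&\eta&=\tau-a^2,\\
r=3:&\quad \tau=\frac{a^2}{(1+\e^3ax)^2-\e^2a^2},&\eta&=\frac{\e a\,(a^2-\e ax-\e^4a^2x^2)}{(1+\e^3ax)^2-\e^2a^2}.
\end{align*}
These expressions are analytic at $\e=0$, where $\tau=a^2$ and $\eta=0$. With the subscript $n$ denoting evaluation at $S^n\omega$, equation \eqref{e.red} becomes
\begin{equation}\label{e.red1}
\tau_nu_{n+1}+\tau_{n-1}u_{n-1}+(b_n+\eta_n+\eta_{n-1})u_n=xu_n .
\end{equation}

\emph{Step 2: The choice of $a$ and $b$.} Let $\mathcal W$ be the Banach algebra of series $w=\sum_{k\in\Z}w_k\zeta^k$ with $w_k\in\mathcal L$ and $\|w\|=\sum_k5^{|k|}\|w_k\|_{\mathcal L}<\infty$. Substitute $x=\zeta+\zeta^{-1}$. We seek solutions of \eqref{e.red1} with $u_{n+1}/u_n=\zeta(1+w(S^n\omega,\zeta))$. This amounts to the vanishing of
\[
\Phi(\e,a,b,w)=\tau\zeta(1+w)+\frac{\tau\circ S^{-1}}{\zeta(1+w\circ S^{-1})}+b+\eta+\eta\circ S^{-1}-\zeta-\zeta^{-1}.
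\]
The map $\Phi$ is smooth from a neighborhood of $(0,1,0,0)$ in $\R\times\mathcal L\times\mathcal L\times\mathcal W$ to $\mathcal W$, and it vanishes at that point. Its derivative there with respect to $(a,b,w)$ sends $(A,B,W)$ to the series $F$ with coefficients
\[
F_k=W_{k-1}-W_{k+1}\circ S^{-1}+2A\,1_{k=1}+2(A\circ S^{-1})\,1_{k=-1}+B\,1_{k=0}.
\]
This linear map is invertible. Indeed, since $\|W_k\|_\infty\to0$ as $|k|\to\infty$, the equations with $|k|\ge2$ are equivalent to
\[
W_k=\sum_{j\ge0}F_{k+1+2j}\circ S^{-j},\qquad W_{-k}=-\sum_{j\ge0}F_{-k-1-2j}\circ S^{j+1}\qquad(k\ge1).
\]
These formulas define bounded operators on $\mathcal W$, because $e^3<5^2$. The equation with $k=0$ determines $B$. The two remaining equations read
\[
2A+W_0=F_1+W_2\circ S^{-1},\qquad 2A-W_0=(F_{-1}-W_{-2})\circ S,
\]
and they determine $A$ and $W_0$. By the implicit function theorem, for small $\e>0$ there is a zero $(a,b,w)$ of $\Phi(\e,\cdot)$, and it tends to $(1,0,0)$ as $\e\to0$. Fix $\e$ so small that $\|w\|\le\frac12$, that $\tau\in[\frac12,2]$ for $|x|\le2$, and that $|f|<1$ exactly on $\Omega_0$. Then $V_\omega$ determines the wells, and hence $\omega$.

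\emph{Step 3: Bounded solutions.} Let $\omega\in\Omega_0$ and $\zeta=e^{i\phi}$ with $0<\phi<\pi$, so that $x=2\cos\phi$. The coefficients $w_k$ are real, and $|\sin(k+1)\phi|\le5^{|k|}\sin\phi$. Hence
\[
\tfrac12\sin\phi\le\operatorname{Im}\big(\zeta(1+w)\big)\le\tfrac32\sin\phi .
\]
Let $u$ be the solution with $u_0=1$ and the ratios prescribed in Step 2. Equation \eqref{e.red1} has real coefficients, so the Wronskian
\[
\tau_n\operatorname{Im}(u_{n+1}\overline{u_n})=\tau_n|u_n|^2\operatorname{Im}\big(\zeta(1+w(S^n\omega,\zeta))\big)
\]
is a positive constant. Thus $u$ is bounded, and $u,\bar u$ are linearly independent. The values of $\psi$ between the wells are bounded combinations of $u_n$ and $u_{n+1}$. So for every $E\in J=(-2\e^2,2\e^2)$, all solutions of $H_\omega\psi=E\psi$ are bounded. On an open interval with this property, the spectrum fills the interval and is purely absolutely continuous \cite{S2}. Every $T$-orbit meets $\Omega_0$, so this holds for all $\omega\in\Omega$.
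\end{proof}

\subsection{Failure of Uniform Large Deviations}

At each of infinitely many energies, we tune the potential so that the cocycle interchanges two lines. This is the mechanism behind the discontinuity example of Bocker and Viana \cite{BV}, and behind the vanishing of the exponent at the band center of a chain with off-diagonal disorder \cite{D}.

\begin{proof}[Proof of Theorem~\ref{t.uld}]
Let $\Omega\subset\{0,2,*\}^\Z$ be defined by forbidding the word $**$. The wells are the positions of $*$. Let $\Omega'$ be the dense invariant set of full measure on which there are infinitely many wells in both directions. For $\omega\in\Omega'$ put
\[
g_n=c_{n+1}-c_n\ge2,\qquad k_n=\min\{g_{n-1},g_n\},\qquad E_n=\sum_{j=1}^{k_n-1}\omega_{c_n+j}3^{-j}+\tfrac12\,3^{1-k_n}.
\]
Then $E_n$ is the midpoint of a gap of $\mathcal C$ of length $3^{-k_n}$. The possible values of $E_n$ form the set $\mathcal M$ of midpoints in the theorem. With $\mathcal E=\mathcal C\cup\mathcal M$, we have
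\begin{equation}\label{e.sep}
|E-E_n|\ge\tfrac12\,3^{-k_n}\qquad\text{for }E\in\mathcal E\setminus\{E_n\}.
\end{equation}

\emph{Step 1: The potential.} Put $\delta=1/100$, and let the potential equal $-\Lambda=-10^9$ off the wells. For $E\in[0,1]$ define $\xi=\xi(E)\in(0,\delta^4)$ by $\xi+\xi^{-1}=E+\Lambda$. Then
\[
t_n=\frac{\xi^{-1}-\xi}{\xi^{-g_n}-\xi^{g_n}}\in(0,\delta^{2g_n}],\qquad r_n:=s_n-\xi=-\xi^{g_n}t_n,\qquad|r_n|\le\delta^{4g_n}.
\]
The function $h(E)=E-2\xi(E)$ has $1\le h'\le2$. We shall set $V_\omega(c_n)=h(E_n)+\beta_n$, so that \eqref{e.red} reads
\begin{equation}\label{e.red2}
t_nu_{n+1}+t_{n-1}u_{n-1}=\big(h(E)-h(E_n)-\beta_n-r_n-r_{n-1}\big)u_n .
\end{equation}
To choose $\beta_n$, consider the following system for unknowns $y_n^\pm(E)$, where $n\in\Z$ and $E\in\mathcal E$:
\begin{align*}
\beta_n&=-y_n^+(E_n)-y_n^-(E_n),\\
y_n^+&=r_n+1_{E\ne E_{n+1}}\frac{t_n^2}{D^+_{n+1}},& D^+_{n+1}&=h(E)-h(E_{n+1})-\beta_{n+1}-r_n-y^+_{n+1},\\
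y_n^-&=r_{n-1}+1_{E\ne E_{n-1}}\frac{t_{n-1}^2}{D^-_{n-1}},& D^-_{n-1}&=h(E)-h(E_{n-1})-\beta_{n-1}-r_{n-1}-y^-_{n-1}.
\end{align*}
We work on the set where $|y_n^+|\le\delta^{g_n}$ and $|y_n^-|\le\delta^{g_{n-1}}$. There $|\beta_n|\le2\delta^{k_n}$. For $E\ne E_{n+1}$, \eqref{e.sep} gives
\[
|D^+_{n+1}|\ge\tfrac12\,3^{-k_{n+1}}-4\delta^{k_{n+1}}\ge\tfrac14\,3^{-g_n}.
\]
So the right side of the equation for $y_n^+$ has modulus at most $\delta^{g_n}$. As a function of $y^\pm_{n+1}(\cdot)$ in the supremum norm, it is Lipschitz with constant $48\cdot9^{g_n}\delta^{4g_n}\le\delta^{g_n}$. The symmetric statements hold for $y_n^-$. By the contraction principle, the system has a unique solution in this set. Uniqueness makes the solution covariant under the shift, so we have defined a function $f$ on $\Omega'$.

\emph{Step 2: $f$ is Lipschitz.} Let $\omega,\omega'\in\Omega'$ agree on $[-N,N]$, and number their wells in this interval in the same way. For such a well, put $d_n=N-|c_n|$. Let $\Delta_n$ be the supremum, over $E$ and both signs, of the difference between the values of $y_n^\pm(E)$ for $\omega$ and for $\omega'$. Let $M=\max_n\Delta_n\delta^{-d_n/2}$.

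If $g_n>d_n/2$ for one of the two sequences, then the same is true for the other, and the values of $y_n^+$ differ by at most $2\delta^{d_n/2}$. Otherwise the sequences agree on $[c_n,c_n+2g_n]$, so they have the same $g_n$ and $E_{n+1}$. The values of $y_n^+$ then differ by at most
\[
\delta^{g_n}\Delta_{n+1}\le\delta^{g_n}M\delta^{(d_n-g_n)/2}\le\delta M\delta^{d_n/2}.
\]
The same applies to $y_n^-$. Hence $M\le\max\{2,\delta M\}$, and so $M\le2$.

Suppose that $c_n=0$. If $k_n\le N$, then both sequences have the same $E_n$, and their values of $\beta_n$ differ by at most $4\delta^{N/2}$. If $k_n>N$, then their values of $E_n$ differ by at most $3^{-N}$, and $|\beta_n|\le2\delta^N$ for both. In either case $|f(\omega)-f(\omega')|\le C3^{-N}$. So $f$ extends to a Lipschitz function on $\Omega$.

\emph{Step 3: Energies in $\mathcal C$.} Here $E\ne E_n$ for all $n$, and $u_{n+1}=t_nu_n/D^+_{n+1}$ defines a solution of \eqref{e.red2}. It satisfies $|u_{n+1}/u_n|\le4\cdot3^{g_n}\delta^{2g_n}\le e^{-g_n}$. Hence $|\psi(c_n)|+|\psi(c_n+1)|\le Ce^{-c_n}$ as $n\to\infty$, and $L(E)\ge1$.

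\emph{Step 4: Energies in $\mathcal M$.} Call a well \emph{marked} if $E_n=E$. The set $\Omega_E$ of sequences with a marked well at $0$ is a nonempty finite union of cylinders. So almost surely there are infinitely many marked wells in both directions.

Let $c_n$ be marked. By the recursion for $y^+$, the solution that vanishes at the next marked well has $\psi(c_n)\ne0$ and $\psi(c_n+1)=(\xi+y_n^+)\psi(c_n)$. Likewise, the solution that vanishes at the previous marked well has $\psi(c_n-1)=(\xi+y_n^-)\psi(c_n)$. Our choice of $\beta_n$ says that $E-V_\omega(c_n)=2\xi+y_n^++y_n^-$. The two solutions are therefore proportional. Thus a nonzero solution that vanishes at one marked well vanishes at exactly every second marked well.

Let $v_0(\omega)$ and $v_1(\omega)$ be the lines of initial vectors of the solutions that vanish at the first and at the second marked well in $[0,\infty)$, respectively. These lines are distinct, and
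\[
A^E(\omega)v_i(\omega)=v_{i'}(T\omega),\qquad i'=i+1_{\Omega_E}(\omega)\bmod2 .
\]
The measure of maximal entropy is Markov. So the extension $(\omega,i)\mapsto(T\omega,i')$, with the uniform measure on $\{0,1\}$, is a finite Markov chain after recoding by blocks. It is irreducible, because some periodic orbit visits $\Omega_E$ exactly once per period: repeat $*$ followed by the digits that define $E$. By Birkhoff's theorem, vectors in $v_0$ and in $v_1$ have the same exponential growth rate, which must then equal $L(E)$. Since $\det A^E=1$, the sine of the angle between the two lines decays along orbits at the rate $2L(E)$. Poincar\'e recurrence forces $L(E)=0$.

Finally, every point of $\mathcal C$ is a limit of points of $\mathcal M$, so $L$ is discontinuous there. On the other hand, ULD on a bounded interval makes the continuous functions $\frac1n\int\log\|A_n^E\|\,d\mu$ converge to $L$ uniformly on that interval. So ULD fails on every open interval that meets $\mathcal C$.
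\end{proof}

\section{Applications -- Proof of Corollaries~\ref{c.fixed} and \ref{c.torus}}\label{s.app}

\begin{proof}[Proof of Corollary~\ref{c.fixed}]
If $T$ has a fixed point, then $\CB_f=\varnothing$ follows from the discreteness of $\CZ_f$ proved in \cite[Theorem~1.1]{ADZ1}. In general we argue in a similar way. Let $V_q\equiv c$, and suppose that $\CB_f\ne\varnothing$. By Theorem~\ref{t.type}, every periodic spectrum then contains $\sigma(H_q)=[c-2,c+2]$. A periodic spectrum has Lebesgue measure at most $4$, with equality only for constant potentials \cite{DS}. So every periodic potential is identically $c$. As periodic points are dense, $f\equiv c$, which is a contradiction.

Hence $\CB_f=\varnothing$ and $\CZ_f$ is countable. By the last paragraph of the proof of Theorem~\ref{t.type}, almost surely $\CZ_f$ contains no eigenvalue of $H_\omega$ or $H_\omega^+$. Theorem~\ref{t.loc} now gives the result.
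\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.torus}]
A Markov partition gives a finite-to-one H\"older factor map $\pi$ from a subshift of finite type onto the torus. It sends an equilibrium state of a H\"older function to Lebesgue measure \cite{Bo}. The function $\lambda f\circ\pi$ is H\"older and nonconstant. The finite invariant set $\pi^{-1}(0)$ consists of periodic points with constant potential, so Corollary~\ref{c.fixed} applies.

For the doubling map, use the full shift on $\{0,1\}$ with the uniform Bernoulli measure and $\pi(\omega)=\sum_{n\ge0}\omega_n2^{-n-1}$. Then apply Corollary~\ref{c.fixed} to $H_\omega^+$.
\end{proof}

\end{document}
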